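# Quasi-analyticity of the KAM curve at a point, and area-preserving maps with convergent Birkhoff normal form

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a real-analytic area-preserving map, we prove that a nontrivial Birkhoff normal form determines the actions of the nearby KAM circles, even when it diverges. This holds at a Diophantine invariant circle, at any irrational elliptic fixed point, and at the boundary of a convex billiard. We deduce that the map is integrable whenever this normal form converges. At a Diophantine circle with twist, the map is then analytically conjugate to its normal form. At an elliptic point it has a smooth first integral that is analytic away from the point, and we construct examples in which analyticity fails at the point. Together these results answer a question of Krikorian for maps in dimension two.

## 1. Introduction

### 1.1 Setting

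Let $\mathbb T=\mathbb R/\mathbb Z$. We consider real-analytic area-preserving maps $F$ of three types.

- **(C) Invariant circle.** $F(\theta,I)=(\theta+\omega_0+O(I),\,I+O(I^2))$ near $\mathbb T\times\{0\}$, with $\omega_0$ Diophantine. Put $z=I$.
- **(E) Elliptic point.** $F$ is a germ at $0\in\mathbb R^2$ whose linear part is the rotation by $2\pi\omega_0$, with $\omega_0$ any irrational number. Put $X+iY=ze^{2\pi i\theta}$ and $I=z^2$.
- **(B) Billiard.** $F$ is the billiard map, near the boundary, of a convex table with analytic boundary of positive curvature. Here $(\theta,z)$ are Lazutkin's coordinates, $I=z^2$ and $\omega_0=0$.

In each case $I=z^a$ with $a\in\{1,2\}$, and $F$ preserves $dI\wedge d\theta$. It is formally conjugate to $(\theta,z)\mapsto(\theta+\hat\nu(z),z)$. We call the formal series $\hat\nu$ the *normal form*. In cases (C) and (E) it is the $I$-derivative of the usual Birkhoff normal form. We assume that it is nonconstant:
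$$\hat\nu(z)=\omega_0+bz^m+\cdots,\qquad b\ne0 .$$
The twist condition means $m=1$ in case (C) and $m=2$ in case (E). In case (B), $m=1$ always. The *action* of a closed curve is $\oint I\,d\theta$.

### 1.2 Previous results

**Quasi-analyticity.** Kolmogorov suggested that solutions of small divisor problems are monogenic functions of the frequency, and Herman asked whether they are quasi-analytic (see [MS]).

For standard-like maps, the KAM curve and Mather's $\beta$-function on the KAM set are determined by their values on a set of frequencies of positive measure [CMS, CMSS]. Trujillo [T] showed that the KAM curve on a $C^\infty$-uniqueness set determines the map. His argument uses the embedded tori, so it does not apply to conjugacy invariants such as the action.

Fierobe, Kaloshin and Trujillo [FKT] proved the positive measure statement for the $\beta$-function of analytic billiards. They ask whether $\beta$ is determined by its jet at one rotation number, or by the Marvizi–Melrose invariants. The classical Carleman criterion already fails for the linearized problem at quadratic irrationals [MS].

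**Convergence of the normal form.** If $\hat\nu$ is constant and $\omega_0$ is Diophantine, the map is analytically linearizable (Rüssmann, Bruno; see [K]). Pérez-Marco [PM] proved that normal forms either always converge or generically diverge. Gong [G] gave divergent examples with Liouville frequency.

Krikorian [K] proved generic divergence in cases (C) and (E). He showed that, under the twist condition, convergence makes the complement of the invariant circles unusually small in measure. His Question 3 asks whether a convergent nondegenerate normal form with Diophantine frequency implies analytic integrability. He remarks that the known quasi-analyticity properties seem too weak to decide this. De la Llave and Saprykina [LS] conjecture a positive answer for invariant tori of flows. Counterexamples with partly degenerate normal form exist in higher dimension [FF].

### 1.3 New results

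**Theorem A.** *Let $F$ and $G$ have the same type and the same nonconstant normal form. Fix $\tau>1$. Let $\omega=\omega_0+b\zeta^m$, with $\zeta\neq0$ real and sufficiently small, and suppose that*
$$\operatorname{dist}(k\omega,\mathbb Z)\ge|\omega-\omega_0|^\tau k^{-\tau}\qquad(k\ge1).\tag{1}$$
*Then $F$ and $G$ have analytic invariant circles near $z=\zeta$ with rotation number $\omega$, and these circles have the same action.*

The frequencies satisfying (1) have density one at $\omega_0$.

**Theorem B.** *Suppose that the normal form of $F$ is nonconstant and converges. Then $F$ has a $C^\infty$ first integral $J=I(1+O(z))$ that is real-analytic on $z\ne0$. Thus a full neighbourhood of $z=0$ is filled with invariant circles.*

*If $m=1$, then $F$ has a real-analytic first integral $z+O(z^2)$. In particular, in case (C) with twist, $F$ is analytically and symplectically conjugate to its normal form.*

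In case (E), smoothness refers to Cartesian coordinates, and it cannot be improved to analyticity.

**Theorem C.** *For every irrational $\omega_0$ there is a germ of type (E) with normal form $\hat\nu=\omega_0+I$ that is not analytically conjugate to its normal form.*

For a billiard, let $L_n$ be the maximal perimeter of an inscribed convex $n$-gon. The Marvizi–Melrose invariants [MM] are the coefficients of the expansion $L_n\sim\sum_{k\ge0}l_kn^{-2k}$.

**Corollary D.** *For analytic tables of positive curvature:*

1. *Two tables with the same Marvizi–Melrose invariants have the same $\beta(\omega)$ for all small $\omega>0$ satisfying (1).*
2. *The series $\sum l_kt^k$ has positive radius of convergence if and only if the billiard has an analytic first integral $z+O(z^2)$ near the boundary.*

The preprints [O] prove that a smooth table of positive curvature is an ellipse if a full grazing annulus is continuously foliated by invariant essential curves. With that result, part 2 says that **the Marvizi–Melrose series of an analytic table converges only for ellipses**. Nothing else here depends on [O].

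**Corollary E.** *Let $F(x,y)=(y,p(y)-x)$, where $p$ is a real polynomial of degree at least 2. At every irrational elliptic periodic point, the normal form $\hat\nu$ is either constant or divergent.*

### 1.4 Method

We approximate the action, as a function of complex frequency, with error $e^{-cQ}$ outside tiny holes around the rationals of denominator at most $Q$. An interval of length $\ell$ contains at most $\ell Q^2+1$ such rationals. This is much less than $Q$ when $1\ll Q\ll1/\ell$, and that range is just large enough to combine with Jensen's inequality. This gives Theorem A. For Theorem B, we show that the obstruction to integrability at each real resonance appears in the action as a sum of squares.

Potential theory on domains with holes was used for this problem in [K]. Quasi-analyticity through fast rational approximation goes back to Beurling and Gonchar. The Newton step in Lemma 2 is that of [LGJV]. Theorem C uses a deformation of the complex structure, as in Berger [B].

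## 2. Invariant curves with complex frequency

Write $\mathbb T_s=\{\theta\in\mathbb C/\mathbb Z:|\operatorname{Im}\theta|<s\}$. A periodic function $g$ has mean $\langle g\rangle$ and Fourier coefficients $g_k$.

A *curve* is a map $K=(\theta+u,v)$ with $u,v$ periodic and holomorphic. Its action $\mathcal A(K)=\langle v(1+u')\rangle$ is unchanged by translating the parameter. A map is *exact* if it preserves the area form and the actions of closed curves. Given $\omega\in\mathbb C$, put $g^+=g(\cdot+\omega)$. We often use the bound
$$|e^{2\pi iw}-1|\ge c\min(1,\operatorname{dist}(w,\mathbb Z)).$$

Let $\Lambda\ge2$ and $\sigma\ge1/\Lambda$. A *$(\Lambda,\sigma,\varepsilon)$-model of frequency $\omega$* is an exact holomorphic map
$$F(\theta,y)=(\theta+\nu(y),y)+f(\theta,y)\quad\text{on }\mathbb T_\sigma\times\{|y|<1/\Lambda\}$$
such that
$$|f|\le\varepsilon,\qquad|\nu'|\le1,\qquad|\nu'(0)|\ge1/\Lambda,\qquad\nu(0)=\omega,\qquad|\operatorname{Im}\omega|\le\sigma/10 .$$
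In Sections 2 and 4, $C$ denotes absolute constants.

**Lemma 1.** *There is an absolute constant $C_0$ such that the following holds when $|\operatorname{Im}\omega|\ge1/\Lambda$ and $\varepsilon\le\Lambda^{-C_0}$.*

*(a) There is a curve $K$ with $F\circ K=K^+$, $\langle u\rangle=0$, and $|u|,|v|\le\Lambda^C\varepsilon$ on $\mathbb T_{\sigma/2}$. It depends holomorphically on parameters.*

*(b) Let $\tilde K$ satisfy $|\tilde u|,|\tilde v|\le\Lambda^{-C_0}$ on $\mathbb T_{\sigma/2}$ and $|F\circ\tilde K-\tilde K^+|\le e$ on $\mathbb T_{\sigma/3}$. Then $|\tilde K(\cdot-\langle\tilde u\rangle)-K|\le\Lambda^Ce$ on $\mathbb T_{\sigma/4}$, and $|\mathcal A(\tilde K)-\mathcal A(K)|\le\Lambda^Ce$.*

*Proof.* Use the Banach algebra norm $\sum|g_k|e^{2\pi|k|s}$, with $s=\sigma/2$ or $\sigma/4$. For $w=(u,v)$ we have $F\circ K-K^+=R(w)-\mathcal Lw$, where
$$\mathcal Lw=(u^+-u-\nu'(0)v,\ v^+-v),$$
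$$R(w)=(\nu(v)-\omega-\nu'(0)v,\,0)+f(\theta+u,v).$$
Let $\mathcal L^{-1}(g_1,g_2)$ be the solution of $\mathcal Lw=(g_1,g_2-\langle g_2\rangle)$ with $\langle u\rangle=0$. Explicitly, for $k\neq0$,
$$v_0=-\frac{\langle g_1\rangle}{\nu'(0)},\qquad v_k=\frac{g_{2,k}}{e^{2\pi ik\omega}-1},\qquad u_k=\frac{g_{1,k}+\nu'(0)v_k}{e^{2\pi ik\omega}-1}.\tag{2}$$
Thus $\|\mathcal L^{-1}\|\le\Lambda^C$.

Taylor expansion in $(u,v)$ and Cauchy's estimates give $\|R(0)\|\le\Lambda^C\varepsilon$. They also show that $R$ is $\Lambda^C(\varepsilon+t)$-Lipschitz on the ball of radius $t\le\Lambda^{-C}$. So $\mathcal L^{-1}R$ is a $\frac12$-contraction of a ball of radius $\Lambda^{-C}$. Its fixed point satisfies
$$w=\mathcal L^{-1}f(\cdot,0)+O(\Lambda^C\varepsilon^2)\tag{3}$$
and $F\circ K=K^++(0,\lambda)$ for a constant $\lambda$. Comparing actions gives $\lambda=0$.

For (b), translate $\tilde K$ so that $\langle\tilde u\rangle=0$. Then $\tilde w=\mathcal L^{-1}R(\tilde w)+O(\Lambda^Ce)$ for $s=\sigma/4$, and the contraction property gives the result. ∎

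The next lemma gives approximately invariant curves at frequencies exponentially close to resonances.

**Lemma 2.** *There are an absolute constant $c_0>0$ and constants $C_\tau$, $\tau\geq0$, with the following property. Let $Q\in[1,\infty]$ and $\varepsilon\le\Lambda^{-C_\tau}$. Suppose that*
$$\operatorname{dist}(k\omega,\mathbb Z)\ge\Lambda^{-1}k^{-\tau}\exp(-c_0\sigma k^{3/2}Q^{-1/2})\qquad(1\le k\le Q).\tag{4}$$
*Then there is a curve $K$ with $|u|,|v|\le\varepsilon^{1/2}$ on $\mathbb T_{\sigma/2}$ and*
$$|F\circ K-K^+|\le\varepsilon^{1/2}e^{-c_0\sigma Q}\quad\text{on }\mathbb T_{\sigma/3}.$$
*For fixed $\Lambda,\sigma,\varepsilon,Q$, the curve depends continuously on the model and holomorphically on holomorphic parameters. It is real when the model is real.*

*Proof.* Put $e_n=\varepsilon^{(3/2)^n}$, $\lambda_n=\log(1/e_n)$, and
$$\delta_n=\frac{\sigma}{200}\Big(2^{-n}+\Big(\frac{\lambda_n}{\sigma Q}\Big)^{1/3}\Big),\qquad Q_n=\frac{\lambda_n}{\delta_n}.$$
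We perform step $n$ as long as $\lambda_n\le c_1\sigma Q$, where $c_1=200^{-3/2}$. For these $n$,
$$Q_n\le Q,\qquad\sigma Q_n^{3/2}Q^{-1/2}\le\lambda_n/c_1,\qquad\sum\delta_n\le\sigma/50 .$$
Let $\Gamma$ be the largest of $\Lambda$, $1/\delta_n$, $Q_n$ and the numbers $|e^{2\pi ik\omega}-1|^{-1}$ for $0<|k|\le Q_n$. By (4),
$$\Gamma\le(\Lambda2^n\lambda_n)^{C(\tau+1)}e_n^{-c_0/c_1}.$$
Choose $c_0\le c_1/2$ small and then $C_\tau$ large, so that every factor $\Gamma^C$ below is at most $e_n^{-1/4}$.

Set $s_0=3\sigma/4$ and $s_{n+1}=s_n-5\delta_n$, and start from $K=(\theta,0)$. The inductive hypothesis on $K=(x,y)$ has two parts:

- $u,v,u',v'$ are bounded by $\sum_{j<n}e_j^{3/4}\le\varepsilon^{1/2}$ on $\mathbb T_{s_n}\cup(\mathbb T_{s_n}+\omega)$;
- the error $E=F\circ K-K^+$ is bounded by $e_n$ on $\mathbb T_{s_n}$.

Put
$$M=\begin{pmatrix}x'&0\\y'&1/x'\end{pmatrix},\qquad\eta=(M^+)^{-1}E,\qquad t=\frac{\partial_yF_1(K)}{x'\,(x')^+}.$$
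Then $|\langle t\rangle|\ge1/(2\Lambda)$. We have $DF(K)K'=(K')^++E'$, and $M$ and $DF$ have determinant 1. Hence, on $\mathbb T_{s_n-\delta_n}$,
$$(M^+)^{-1}DF(K)M=\begin{pmatrix}1&t\\0&1\end{pmatrix}+O(\Gamma^Ce_n).$$
Exactness gives $\mathcal A(K^++E)=\mathcal A(K^+)$. After integrating by parts, this reads
$$\langle\eta_2\rangle=-\langle E_2E_1'\rangle=O(\Gamma^Ce_n^2).$$

Let $\Pi$ be the projection on the modes $0<|k|\le Q_n$. Solve
$$\xi_2^+-\xi_2=\Pi\eta_2,\qquad\xi_1^+-\xi_1=\Pi(\eta_1+t\xi_2),$$
with means fixed by $\langle\xi_1\rangle=0$ and $\langle\eta_1+t\xi_2\rangle=0$. Both $\xi$ and $\xi^+$ are $O(\Gamma^Ce_n)$ on $\mathbb T_{s_n}$. The error of $K+M\xi$ is
$$M^+\big((1-\Pi)(\eta_1+t\xi_2),\ (1-\Pi)\eta_2\big)+O(\Gamma^Ce_n^2).$$
On $\mathbb T_{s_{n+1}}$, the modes $|k|>Q_n$ contribute at most $\Gamma^Ce_ne^{-Q_n\delta_n}=\Gamma^Ce_n^2$. So the new error is at most $e_{n+1}$. The correction and its derivative are at most $e_n^{3/4}$. This closes the induction.

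If $Q<\infty$, we stop when $\lambda_n>c_1\sigma Q$, and then $e_n\le\varepsilon^{1/2}e^{-c_0\sigma Q}$. If $Q=\infty$, we take the uniform limit. The cutoffs and the number of steps do not depend on the model, which gives the last assertions. ∎

## 3. Quasi-analyticity

### 3.1 Admissible germs

Let $F$ be a real-analytic germ along the circle $z=0$ that preserves this circle and $dI\wedge d\theta$. We call it *admissible* if the following two conditions hold.

**(i)** There are real-analytic germs $\Phi_N=(\theta+O(z),z+O(z^2))$ preserving $dI\wedge d\theta$, with $\Phi_{N'}=\Phi_N+O(z^N)$ for $N'\ge N$, such that
$$\Phi_N^{-1}F\Phi_N=(\theta+\nu_N(z),z)+O(z^N).$$
Here $\nu_N$ is the sum of $\hat\nu$ if it converges, and its truncation at degree $N$ otherwise.

**(ii)** Either $\omega_0$ is rational or Diophantine, or $F$ is of type (E). In the second alternative, $\Phi_N$ is analytic in $(X,Y)$ and the Cartesian remainder has order at least $N+1$.

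All these maps are exact, because $I\,d\theta$ vanishes on $z=0$. Types (C) and (E) are admissible by Birkhoff's construction. If $\hat\nu$ converges, the normal form map is itself admissible.

For type (B), let $s$ be arclength, $\varrho$ the radius of curvature, and $\phi$ the angle with the tangent. Lazutkin's coordinates [L] are
$$\theta=\kappa\int_0^s\varrho^{-2/3}ds,\qquad z=4\kappa\varrho^{1/3}\sin(\phi/2),\qquad\kappa^{-1}=\oint\varrho^{-2/3}ds .$$
In these coordinates $F=(\theta+z+O(z^3),z+O(z^4))$, and
$$z^2d\theta=8\kappa^3(1-\cos\phi)\,ds.\tag{5}$$
Suppose inductively that, for some $n\ge3$ and some polynomial $\nu$,
$$F=\big(\theta+\nu(z)+z^ng_1(\theta)+O(z^{n+1}),\ z+z^{n+1}g_2(\theta)+O(z^{n+2})\big).$$
Area preservation gives $g_1'+(n+2)g_2=0$. Conjugate by the time-one map of the area-preserving field $((n+1)z^{n-1}\chi,-z^n\chi')$. This replaces $g_1$ by $g_1-(n+2)\chi'$. Choose $\chi(\theta)$ to make this constant. The new $g_2$ then vanishes, which advances $n$ and proves (i).

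### 3.2 The complex action

Fix $N$ large in terms of $m$ and $\tau$, and replace $F$ by $\Phi_N^{-1}F\Phi_N$. Put $\omega(\zeta)=\omega_0+b\zeta^m$. Define $Z_N(\zeta)=\zeta+O(\zeta^2)$ by $\nu_N(Z_N(\zeta))=\omega(\zeta)$. For small $r$ and $r_0$, let
$$\mathbb A_r=\{r^2<|\zeta|<8r\},\qquad\mathcal O=\{|\zeta|<r_0,\ |\operatorname{Im}\zeta^m|>|\zeta|^{2m}\}.$$

For $\zeta\in\mathbb A_r$, use the coordinate $y$ given by $z=Z_N(\zeta)(1+y)^{1/a}$. Then $F$ is a model of frequency $\omega(\zeta)$, holomorphic in $\zeta$, with
$$\Lambda=r^{-m(\tau+6)},\qquad\varepsilon=r^{N/2},\qquad\sigma=\sigma_0,$$
where $\sigma_0\in(0,1/100)$ is fixed.

In case (E) we may also take $\sigma=\frac1{8\pi}\log\frac1r$. Indeed, on that strip the complex Cartesian coordinates $ze^{\pm2\pi i\theta}$ have modulus between $cr^{9/4}$ and $Cr^{3/4}$. The perturbation is therefore $O(r^{3N/4-3})$.

For $\zeta\in\mathcal O$, Lemma 1 gives an invariant curve $K_\zeta$. By part (b), it is independent of the choices of $r$ and $\sigma$. Its action
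$$A_F(\zeta)=\oint_{K_\zeta}I\,d\theta$$
is holomorphic on $\mathcal O$. We need two properties of this function.

**Asymptotic expansion.** For $N'\ge N$, consider the curve $\Phi_N^{-1}\Phi_{N'}(\theta,Z_{N'}(\zeta))$. On a strip depending on $N'$, it is $O(|\zeta|^{N-m})$-close to the flat curve and has error $O(|\zeta|^{N'-1})$. By Lemma 1(b), a translate of it is $O(|\zeta|^{N'-C})$-close to $K_\zeta$, with $C$ independent of $N'$. Hence
$$A_F(\zeta)=Z_{N'}(\zeta)^a+O(|\zeta|^{N'-C})\quad\text{on }\mathcal O.\tag{6}$$

**Approximation.** Given $r$ and a finite $Q\geq1$, define the *holes* as the sets
$$|\omega(\zeta)-p/q|<\rho_q:=r^{5m}\exp(-c_0\sigma q^{3/2}Q^{-1/2}),$$
where $p/q$ is reduced and $q\le Q$. They do not meet $\mathcal O\cap\mathbb A_r$. On the complement of the holes in $\mathbb A_r$, condition (4) holds with strict inequality. Lemmas 2 and 1(b) give a function $g_F$, holomorphic near that complement, such that
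$$|g_F|\le\tfrac12,\qquad|A_F-g_F|\le\tfrac12e^{-c_0\sigma Q}\ \text{ on }\mathcal O\cap\mathbb A_r.\tag{7}$$

### 3.3 The uniqueness theorem

**Proposition 3.** *Let $F$ and $G$ be admissible, with the same $a$, the same nonconstant $\hat\nu$, and the same alternative in (ii). Then $A_F=A_G$ on $\mathcal O$.*

*Proof.* Put $h=A_F-A_G$ and $g=g_F-g_G$. Then $|h|\le1$, and $h=O(|\zeta|^n)$ for every $n$ by (6). Suppose that $h\not\equiv0$ on a component $S$ of $\mathcal O$. This component contains a sector of opening $\pi/(2m)$ at $0$. Let
$$H(s)=\sup\{|h(\zeta)|:\zeta\in S,\ |\zeta|=s\}.$$
Say that $\mathrm P(r,\mu)$ holds if $H(s)\ge e^{-\mu}$ on a subset of $[r,2r]$ of measure at least $r/2$.

**Step 1. For each $\eta>0$, $\mathrm P(r,\eta r^{-m})$ holds for all small $r$.**

In the variable $t=\zeta^m$, the domain $S$ contains a closed disc tangent to $\mathbb R$ at $0$, with $0$ removed. Since $h$ is bounded and not identically zero, Jensen's inequality shows that $\log|h|$ is integrable on the boundary of this disc. Consequently
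$$\int_0\log(1/H(s))\,s^{m-1}ds<\infty .$$
Chebyshev's inequality gives the claim.

**Step 2. Propagation to smaller scales.** *There is $C_2$ with the following property. For each $\lambda\in(0,\frac1{10})$ there is $\eta>0$ such that, if $\mu\ge1$, $r\le\eta$, $\mu r^m\le\eta$ and $\mathrm P(r,\mu)$ holds, then*
$$H(s)\ge\exp(-C_2\mu\log(1/\lambda))\qquad(\lambda r\le s\le r).\tag{8}$$

Use (7) with $\sigma=\sigma_0$ and $Q=B\mu$, where $B=B(\lambda)$ is chosen below. Put $c=c_0\sigma_0$ and $\ell=|b|(8r)^m$. In this step the constants $C$ depend only on $m$.

A hole meeting $\mathbb A_r$ has $|p/q-\omega_0|\le2\ell$. List these fractions as $p_j/q_j$, $0\le j\le n$, in order of nondecreasing denominator. For $j\geq1$, two of the first $j+1$ fractions are within $4\ell/j$ of each other. They are also at least $q_j^{-2}$ apart. Hence
$$q_j^2\ge j/(4\ell),\qquad n\le4\ell Q^2 .$$
Define
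$$w_j=\frac{cQ}{\log(3\ell/\rho_{q_j})},\qquad U(\zeta)=\sum_jw_j\log\frac{3\ell}{|\omega(\zeta)-p_j/q_j|}.$$
Then $U\ge0$ on $\mathbb A_r$, and $U\ge cQ$ on the closed holes.

We have $\log(3\ell/\rho_q)\ge\log(1/r)+cq^{3/2}Q^{-1/2}$. This gives $w_0\le cQ/\log(1/r)$ and, for $j\ge1$,
$$w_j\le(Q/q_j)^{3/2}\le(4\ell Q^2/j)^{3/4}.$$
Therefore
$$\sum_jw_j\le\frac{cQ}{\log(1/r)}+16\ell Q^2\le\mu,\tag{9}$$
provided that $\eta$ is small in terms of $B$.

Define
$$v=\max(\log|g|-U,\,-cQ/2)$$
outside the holes, and $v=-cQ/2$ in the holes. This function is nonpositive and subharmonic on all of $\mathbb A_r$.

On $|\zeta|=s$ we have $|\omega(\zeta)-p/q|\ge\big||b|s^m-|p/q-\omega_0|\big|$. By (9), the mean of $\sup_{|\zeta|=s}U$ over $s\in[r,2r]$ is thus at most $C\mu$. Chebyshev's inequality and $\mathrm P(r,\mu)$ give a point $\zeta_1\in S$ with
$$r\le|\zeta_1|\le2r,\qquad|h(\zeta_1)|\ge e^{-\mu}/2,\qquad U(\zeta_1)\le C\mu .$$
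If $cB\ge3$, then (7) gives $v(\zeta_1)\ge-C\mu$.

Apply the sub-mean value inequality along chains of discs starting at $\zeta_1$. It shows that the area mean of $-v$ on $r\le|\zeta|\le2r$ is at most $C\mu$. So the circular mean of $-v$ is at most $C\mu$ at some radius in $[r,2r]$.

The circular mean of $-v$ is a nonnegative concave function of $\log s$ for $r^2<s<8r$. It is therefore at most $C\mu\log(1/\lambda)$ for every $s\in[\lambda r,r]$. Each of these circles then contains a point of $S$ where $v\ge-C_1\mu\log(1/\lambda)$. The constant $C_1$ does not depend on $B$.

Choose $B$ so that $cB/2>C_1\log(1/\lambda)+2$. At such a point $v>-cQ/2$, so $\log|g|\ge v$. By (7), $|h|\ge|g|/2$ there. This proves (8).

**Step 3. For each $\delta\in(0,1)$ there is $C_\delta$ such that**
$$H(s)\ge\exp(-C_\delta s^{-\delta})\quad\text{for all small }s.\tag{10}$$

Choose $\lambda$ with $C_2\log(1/\lambda)\le\lambda^{-\delta}$. By Step 2, $\mathrm P(r,\mu)$ implies $\mathrm P(\lambda r,\lambda^{-\delta}\mu)$. The quantity $\mu r^m$ decreases, so we can iterate indefinitely, starting from Step 1. The resulting bounds (8) give (10).

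**Step 4. Flatness contradicts (10).**

We first find $\delta_0>0$, radii $r_n\to0$ and numbers $k_n\ge r_n^{-\delta_0}$ with the following property. For every $r\le r_n$ there is a function $g_r$, holomorphic on *all* of $\mathbb A_r$, such that
$$|g_r|\le1,\qquad|h-g_r|\le\Big(\frac r{e\,r_n}\Big)^{k_n}\ \text{ on }S\cap\mathbb A_r.\tag{11}$$

Suppose that $\omega_0$ is rational or Diophantine. For some $\delta_1\in(0,1)$, no hole meets $\mathbb A_r$ when $Q=r^{-\delta_1}$ and $r$ is small. The error in (7) is then $\exp(-cr^{-\delta_1})$. This gives (11) for any small $r_n$, with $k_n=c\delta_1r_n^{-\delta_1}$.

In case (E), let $q_n$ be the continued fraction denominators of $\omega_0$. Take $Q=q_n-1$ and $r_n=q_n^{-3}$. For $q\le Q$ we have $|\omega_0-p/q|\ge1/(2q_n^2)$, so again no hole meets $\mathbb A_r$. Using the wide strip, the error in (7) is $r^{c_0Q/(8\pi)}$. This gives (11) with $k_n=c_0Q/(8\pi)$.

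Fix a large $n$, write $k=k_n$, and expand $g_r=\sum_{j\in\mathbb Z}\gamma_j(r)\zeta^j$. Apply the two-constants theorem to $g_r-g_{r/2}$ on $r/4<|\zeta|<4r$. For some $\vartheta=\vartheta(m)>0$, it gives
$$|\gamma_j(r)-\gamma_j(r/2)|\,r^j\le2\Big(\frac r{e\,r_n}\Big)^{\vartheta k}.$$
Since $h$ is flat, the same theorem gives $\gamma_j(r)r^j=O(r^{\vartheta k})$ as $r\to0$. So $\gamma_j(r)\to0$ when $|j|\le\vartheta k/2$. Summing over $r=2^{-i}r_n$ yields
$$|\gamma_j(r_n)|\,r_n^j\le4e^{-\vartheta k}\qquad(|j|\le\vartheta k/2).$$
For the other $j$, Cauchy's estimate gives $|\gamma_j(r_n)|r_n^j\le4^{-|j|}$. Hence $H(r_n)\le e^{-c'k_n}$, with $c'>0$ independent of $n$. This contradicts (10) for $\delta<\delta_0$. ∎

### 3.4 Proof of Theorem A

Let $r=|\zeta|$ and consider the triangle
$$\Delta=\{\omega':|\operatorname{Re}\omega'-\omega|\le\operatorname{Im}\omega'\le|\omega-\omega_0|/2\}.$$
On $\Delta$ we have $\operatorname{dist}(k\omega',\mathbb Z)\ge\frac12\operatorname{dist}(k\omega,\mathbb Z)\ge\Lambda^{-1}k^{-\tau}$. Lemma 2 with $Q=\infty$ gives invariant curves of $F$ and of $G$. They are continuous on $\Delta$, holomorphic in its interior, and real at the vertex $\omega$.

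On the upper part of $\Delta$, their actions are $A_F$ and $A_G$, by Lemma 1(b). These are equal by Proposition 3. Hence the actions agree throughout $\Delta$, including at $\omega$. ∎

## 4. An analytic action forces integrability

Krikorian [K] anticipated a result of this kind for Mather's function. Write $R(x,s)=\{|\operatorname{Re}y|<x,\ |\operatorname{Im}y|<s\}$.

**Proposition 4.** *There is an absolute constant $C_3$ with the following property. Let $1/\Lambda_*\le\sigma_0\le1/100$. Let $F=F_*+f$, with $F_*=(\theta+\nu(y),y)$, be real, holomorphic and exact on $\mathbb T_{\sigma_0}\times R(1,\sigma_0)$. Assume that*
$$|\nu'|\le1,\qquad|\operatorname{Re}\nu'|\ge1/\Lambda_*,\qquad|f|\le\varepsilon_0\le\Lambda_*^{-C_3}.$$
*For $y\in R(0.9,\sigma_0/10)$ with $|\operatorname{Im}y|>\sigma_0/100$, let $K_y$ be the curve near $\mathbb T\times\{y\}$ of frequency $\nu(y)$ given by Lemma 1. Assume that $\mathcal A(K_y)=y$ for all these $y$.*

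*Then there is a real holomorphic function $\psi$ on $\mathbb T_{\sigma_0/8}\times R(\frac12,\sigma_0/20)$, with $|\psi-y|\le\varepsilon_0^{1/4}$, such that $K_y$ is the graph of $\psi(\cdot,y)$ wherever both are defined.*

*Proof.* The assumptions give
$$|y-y'|/\Lambda_*\le|\nu(y)-\nu(y')|\le|y-y'|.$$
Taking $y'=\bar y$ gives the same comparison between $|\operatorname{Im}\nu(y)|$ and $|\operatorname{Im}y|$. Set $x_0=1$ and
$$\varepsilon_n=\varepsilon_0^{(5/4)^n},\qquad\sigma_n=100^{-n}\sigma_0,\qquad x_{n+1}=x_n-5\sigma_n,\qquad\Lambda_n=\varepsilon_n^{-\alpha}.$$
Choose the absolute constant $\alpha>0$ so that all factors $\Lambda_n^C$ below, and $\Lambda_n^{C_0}$, are at most $\varepsilon_n^{-1/100}$. Then choose $C_3$ so that $\Lambda_*$, $1/\sigma_{n+1}$ and $\log(1/\varepsilon_n)$ are at most $\Lambda_n^{1/20}$ for every $n$. Put
$$Y_n=\{|\operatorname{Re}y|<x_n-\sigma_n,\ \ \Lambda_n^{-1/2}<|\operatorname{Im}y|<\sigma_n/10\}.$$

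We construct real exact maps $F_n$, starting with $F_0=F$, that have two properties:

- $|F_n-F_*|\le\varepsilon_n$ on $\mathbb T_{\sigma_n}\times R(x_n,\sigma_n)$;
- for $y\in Y_n$, the invariant curve $K^n_y$ of $F_n$ given by Lemma 1 has action $y$.

For $n=0$, the second property follows by analytic continuation. Assume both at step $n$. We drop the index and write $f=F_n-F_*$.

**Step 1. The resonant coefficients are small.**

Let $Q=2\sigma^{-1}\log(1/\varepsilon)$ and $d=1/(2Q^2)$. Call $y_*$ *resonant* if $k\nu(y_*)\in\mathbb Z$ for some $1\le k\le Q$. Resonant points are real and at least $2d$ apart. At points of $R(x-\sigma,\sigma/10)$ at distance at least $d$ from them, all divisors of order at most $Q$ exceed $\Lambda^{-C}$.

Write $K_y=(\theta+u,y+v)$. Define $(u^1,v^1)$ by (2), centred at $y$, with right side the modes $|k|\le Q$ of $f(\cdot,y)$. These functions are meromorphic in $y$. By (3),
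$$(u,v)=(u^1,v^1)+O(\Lambda^C\varepsilon^2)\quad\text{on }Y.$$
Averaging the first component of the invariance equation, and using $\mathcal A(K_y)=y$, gives
$$\langle\nu(y+v)-\nu(y)+f_1(\theta+u,y+v)\rangle=0,\qquad\langle v\rangle=-\langle v\,\partial_\theta u\rangle .$$
Expanding to second order, we obtain
$$T(y)-\langle f_1\rangle=O(\Lambda^C\varepsilon^3)\quad\text{on }Y,\tag{12}$$
where
$$T=\nu'\langle v^1\partial_\theta u^1\rangle-\tfrac12\nu''\langle(v^1)^2\rangle-\langle u^1\partial_\theta f_1+v^1\partial_yf_1\rangle .$$

Consider a closed disc of radius $d$ in $R(x-\sigma,\sigma/10)$. Since $d\ge\Lambda^{-1/5}/8$, at least $99\%$ of its boundary lies in $Y$. So a holomorphic function bounded by $1$ on the disc, and by $\varepsilon^t$ on its intersection with $Y$, is bounded by $\varepsilon^{0.99t}$ at the centre. Since $T=O(\Lambda^C\varepsilon^2)$ on $Y$, this gives
$$|\langle f_1\rangle|\le\varepsilon^{1.97}\quad\text{on }R(x-2\sigma,\sigma/20).\tag{13}$$

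Let $y_*$ be resonant, with $|y_*|<x-2\sigma$. At $y_*$, the pole of $v^1$ has order at most one and that of $u^1$ at most two. So only the first term of $T$ can have a triple pole. If $k\nu(y_*)\in\mathbb Z$, the leading Laurent terms of $v^1_k$ and $(\partial_\theta u^1)_k$ are, respectively,
$$\frac{f_{2,k}(y_*)}{2\pi ik\,\nu'(y_*)(y-y_*)}\qquad\text{and}\qquad\frac{f_{2,k}(y_*)}{2\pi ik\,\nu'(y_*)(y-y_*)^2}.$$
Since $f$ is real, it follows that
$$\lim_{y\to y_*}(y-y_*)^3\big(T-\langle f_1\rangle\big)=\frac1{4\pi^2\nu'(y_*)}\sum_{\substack{0<|k|\le Q\\k\nu(y_*)\in\mathbb Z}}\frac{|f_{2,k}(y_*)|^2}{k^2}.\tag{14}$$
The function under the limit is holomorphic on $|y-y_*|\le d$, and it is bounded by $1$ there by the maximum principle. By (12) and the preceding observation, its value at $y_*$ is at most $\varepsilon^{2.96}$. All terms in (14) have the same sign. Therefore
$$|f_{2,k}(y_*)|\le\varepsilon^{1.47}\qquad\text{if }k\nu(y_*)\in\mathbb Z,\ 0<|k|\le Q.\tag{15}$$

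**Step 2. A conjugation without holes.**

Write $X_P=(\partial_yP,-\partial_\theta P)$, and put
$$P=-\sum_{k\ne0}\frac{f_{2,k}(y)}{2\pi ik}e^{2\pi ik\theta}.$$
Since $\det DF=1$, the field $DF_*^{-1}f=(f_1-\nu'f_2,f_2)$ has divergence $O(\Lambda^C\varepsilon^2)$. Exactness gives $\langle f_2\rangle=-\langle f_2\partial_\theta f_1\rangle$. Together with (13), these facts imply
$$f=DF_*\,X_P+O(\varepsilon^{1.9})\quad\text{on }D:=\mathbb T_{\sigma/20}\times R(x-3\sigma,\sigma/20).$$

Define $Q'<Q$ by $e^{-2\pi Q'\sigma}=\varepsilon^{1/2}$. For $0<|k|\le Q'$, let $\chi_k$ be $P_k/(e^{2\pi ik\nu}-1)$ minus its principal parts at the poles in $R(x-2\sigma,\sigma)$. There are at most $2Q'+1$ such poles. They are simple, and by (15) their residues are at most $\Lambda\varepsilon^{1.47}$.

We have $|\chi_k|\le\Lambda^C\varepsilon$ on $R(x-3\sigma,\sigma/20)$. This is immediate at distance at least $d$ from the resonant points, and follows elsewhere from the maximum principle.

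Put $\chi=\sum\chi_ke^{2\pi ik\theta}$, which is a real function. On $D$, the factors $e^{2\pi ik\theta}$ and $e^{2\pi ik(\theta+\nu)}$ are at most $\varepsilon^{-1/20}$ for $|k|\leq Q'$. The modes $|k|>Q'$ of $P$ contribute $O(\Lambda^C\varepsilon^{1.475})$. At a removed pole $y_*$ we also have
$$\Big|\frac{e^{2\pi ik\nu(y)}-1}{y-y_*}\Big|\le2\pi|k|e^{2\pi|k|\sigma/20}.$$
Combining these bounds gives
$$|\chi|\le\varepsilon^{0.94},\qquad|\chi\circ F_*-\chi-P|\le\varepsilon^{1.4}\quad\text{on }D.$$

Let $\Xi_n$ be the time-one map of $X_\chi$. It is real and exact, and it is $\varepsilon^{0.9}$-close to the identity in $C^2$ on $\mathbb T_{\sigma/25}\times R(x-4\sigma,\sigma/25)$. We have $X_\chi\circ F_*=DF_*X_{\chi\circ F_*}$. Hence, on $\mathbb T_{\sigma/50}\times R(x-4\sigma,\sigma/50)$,
$$F_n\circ\Xi_n-\Xi_n\circ F_*=DF_*\,X_{P+\chi-\chi\circ F_*}+O(\varepsilon^{1.8})=O(\varepsilon^{1.39}).$$
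So $F_{n+1}=\Xi_n^{-1}F_n\Xi_n$ has the first required property.

For the second, take $y\in Y_{n+1}$ with $|\operatorname{Im}y|>\sigma_{n+1}/20$. Then $y\in Y_n$. Apply Lemma 1(b) to $F_n$, viewed as a $(\Lambda_n,\sigma_{n+1},\varepsilon_n)$-model. It shows that $\Xi_n\circ K^{n+1}_y$ is a small translate of $K^n_y$. So $K^{n+1}_y$ has action $y$. By analytic continuation, this holds on both components of $Y_{n+1}$.

**Step 3. Crossing the real axis.**

Let $\Psi_n=\Xi_0\circ\dots\circ\Xi_{n-1}$. These maps are $O(\varepsilon_0^{0.9})$-close to the identity in $C^2$, and they converge in $C^1$ on the real domain. Denote the phase coordinates by $(\theta,p)$. For $y\in Y_n$, put
$$c_k(y)=\oint_{\Psi_n\circ K_y^n(\mathbb T)}e^{-2\pi ik\theta}\,p\,d\theta .$$
By the end of Step 2 and Cauchy's theorem, these definitions agree on overlaps. They give a holomorphic function on $R(0.9,\sigma_0/10)\setminus\mathbb R$, bounded by $C\exp(2\pi|k|\varepsilon_0^{0.8})$.

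As $y$ tends to a real point, $n\to\infty$ and the curves $\Psi_n\circ K^n_y$ converge in $C^1$. The limit is the same from both sides. So $c_k$ extends continuously across $\mathbb R$, and it is holomorphic there by Morera's theorem.

For $|\operatorname{Im}y|>\sigma_0/100$, the curve $K_y$ is a graph over $\mathbb T_{0.4\sigma_0}$, and the $c_k(y)$ are the Fourier coefficients of that graph. Thus $c_0=y$ and, for $k\ne0$,
$$|c_k|\le\varepsilon_0^{0.9}e^{-0.8\pi|k|\sigma_0}.$$
A circle of radius $\sigma_0/20$ centred in $R(\frac12,\sigma_0/20)$ has at least half its length in this region. The sub-mean value inequality for $\log|c_k|$ gives
$$|c_k|\le C\varepsilon_0^{0.45}e^{-0.3\pi|k|\sigma_0}\quad\text{on }R(\tfrac12,\sigma_0/20).$$
The function $\psi=\sum c_k(y)e^{2\pi ik\theta}$ has the required properties. ∎

## 5. Proofs of Theorem B and the corollaries

**Proof of Theorem B.** Let $\nu$ be the sum of $\hat\nu$. Then $\nu_N=\nu$, and $Z_N=Z$ does not depend on $N$. Apply Proposition 3 to $F$ and its normal form map. It shows that the curve $K_\zeta$, whose frequency is $\nu(w)$ with $w=Z(\zeta)$, has action exactly $w^a$. Write this curve as a graph $z=\varphi(\theta,w)$.

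Let $w_0\neq0$ be real and small, and put $r=|w_0|$. Use the coordinate $y$ defined by $I=w_0^a(1+y/(10m))$. Proposition 4 applies with $\Lambda_*=r^{-m-1}$ and $\varepsilon_0=r^{N/2}$. It extends $\varphi$ across the real axis near $w_0$.

By the identity theorem, these extensions patch together. For some fixed $\gamma>0$, we obtain a real holomorphic function $\varphi=w+O(w^2)$ for $\theta\in\mathbb T_{\sigma_0/8}$ and small $w$ in the two sectors $|\arg(\pm w)|<2\gamma$. Where the angle from the real axis exceeds $\gamma$, its graph is the original curve $K_\zeta$. All its graphs are invariant, by analytic continuation.

For real $w\ne0$, Cauchy's estimate gives $\partial_w\varphi=1+O(w)$. Solving $z=\varphi(\theta,w)$ gives a first integral $w=j(\theta,z)$ that is analytic for $z\ne0$. Put $J=j^a$.

To prove smoothness, let $\varphi_{N'}(\cdot,w)$ be the function whose graph is $\Phi_N^{-1}\Phi_{N'}(\mathbb T\times\{w\})$. As in the proof of (6), $\varphi-\varphi_{N'}=O(|w|^{N'-C})$ in the outer parts of the sectors, for $\theta$ in some complex strip. The two-constants theorem gives the bound $O(|w|^{\vartheta(N'-C)})$ for $|\arg(\pm w)|\le\gamma$, with $\vartheta>0$ independent of $N'$.

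By Cauchy's estimates, $J-I\circ\Phi_{N'}^{-1}\Phi_N$ and its derivatives vanish at $z=0$ to an order that tends to infinity with $N'$. Hence $J$ is $C^\infty$. In case (E) this holds in Cartesian coordinates, because $I\circ\Phi_{N'}^{-1}\Phi_N$ is analytic in them.

If $m=1$, the two sectors and $Z(\mathcal O)$ cover a punctured disc. The bounded function $\varphi$ then extends holomorphically to $w=0$, so $j=z+O(z^2)$ is analytic. In case (C), the analytic action-angle coordinates of $j$ conjugate $F$ to its normal form. ∎

**Proof of Corollary D.** Put $\lambda=z^2d\theta$, and define $\Sigma$ by $F^*\lambda-\lambda=d\Sigma$ and $\Sigma|_{z=0}=0$. By (5), $\Sigma$ is $8\kappa^3$ times the arc length minus the chord length.

In the coordinates $\Phi_N$, the function $\Sigma$ is cohomologous to $\int_0^zz^2d\nu_N+O(z^N)$. A periodic orbit of rotation number $1/n$ stays $O(n^{1-N})$-close to the circle $\nu_N=1/n$. Averaging $\Sigma$ over such an orbit gives the classical formal identity (see [MM, S])
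$$\sum_{k\ge1}(2k+1)\,l_k\,\omega^{2k}=-\frac{\hat\nu^{-1}(\omega)^2}{8\kappa^3},\tag{16}$$
where $\hat\nu^{-1}(\omega)=\omega+\cdots$ is the compositional inverse. Thus the invariants determine $\kappa$, $\hat\nu$ and the perimeter $l_0$. Moreover, their series converges exactly when $\hat\nu$ does.

*Part 1.* Along a holomorphic family of invariant curves, put $W(\omega)=\langle\Sigma\circ K\rangle$. Differentiating $F\circ K=K^+$ gives
$$W'(\omega)=\big\langle\lambda_{K^+}\big((\partial_\omega K)^++(K')^+\big)-\lambda_K(\partial_\omega K)\big\rangle=\oint_K\lambda .$$
Also $W\to0$ as $\omega\to0$ in $\mathcal O$. By Proposition 3, the two tables have the same $W$ on $\mathcal O$. As in Section 3.4, they then have the same $W$ at the real frequencies satisfying (1).

Orbits on invariant graphs are minimizing [S], so at these frequencies $\beta(\omega)$ is minus the mean chord length. Therefore $\beta(\omega)=W(\omega)/(8\kappa^3)-l_0\omega$, which is the same for both tables.

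*Part 2.* If the series converges, Theorem B gives the integral. Conversely, let $j=z+O(z^2)$ be an analytic integral. The rotation number of the circle $j=w$ and the square root $w+O(w^2)$ of its action are analytic in $w$. Hence $\hat\nu$ converges, and (16) applies. ∎

Ellipses have such an integral, namely Joachimsthal's.

**Proof of Corollary E.** Suppose that $\hat\nu$ converges and is nonconstant. By Theorem B, the return map has a first integral whose nearby levels are regular circles. By area preservation, it is conjugate to a rotation on each of them. The rotation number is continuous and nonconstant, so one circle consists of periodic points with a common period. But every iterate of a generalized Hénon map has only finitely many fixed points [FM]. ∎

## 6. Proof of Theorem C

An elliptic point also has resonances at negative values of $I$, which lie in the complex domain. For those with odd denominator, the sum corresponding to (14) has alternating signs. We use this to insert resonances that the normal form cannot detect.

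Write $w^*=-1/\bar w$.

**Lemma 5.** *For every $R>1$ there is a holomorphic function $V\not\equiv0$ on $1/R<|w|<R$ such that*
$$V(w^*)=\overline{V(w)},\qquad\oint_{|w|=1}V^n\,\frac{dw}w=0\quad(n\ge1).$$

*Proof.* Let $t=1/(10R)$ and $D=\{|w-t|\le t/4\}$. Let $\gamma$ be the circle with diameter $[-2/t,t/2]$. The involution $*$ preserves $\gamma$ and exchanges its two sides. The unit circle encloses $0$ and $D$ but not $D^*$. The circle $\gamma$ encloses $0$ and $D^*$ but not $D$.

Fix a small $\eta>0$. By Runge's theorem there is a polynomial $g$ with $|g|\le\eta$ on and inside $\gamma$, and $|g-4(w-t)/t|\le\eta$ on $D$. Put
$$V_0(w)=g(w)+\overline{g(w^*)}.$$
This Laurent polynomial has the required symmetry. It satisfies $|V_0|\le2\eta$ on $\gamma$ and $|V_0|\ge\frac12$ on $\partial D$. By Rouché's theorem it has exactly one zero in $D$.

Let $\varphi_j$ be the principal part of $V_0^{-j}$ at this zero, and put $h_j(w)=\varphi_j(w)-\overline{\varphi_j(w^*)}$. Cauchy's formula on $\partial D$ gives $|h_j|,|h_j'|\le C2^j$ on $\gamma$ and on $1/(2R)\le|w|\le2R$. Here $C$ does not depend on $\eta$ or $j$.

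Each of the forms $\alpha=V_0^n\,dw/w$ and $\alpha=V_0^n\,dh_j$ pulls back to $-\bar\alpha$ under $*$. Hence $\frac1{2\pi i}\oint_{|w|=1}\alpha$ is real. The residue of $V_0^n\,dh_j$ in $D$ is that of $V_0^n\,d(V_0^{-j})$, namely $-n\delta_{nj}$. By symmetry its residue in $D^*$ is $n\delta_{nj}$. Moving the contour to $\gamma$ gives
$$\frac1{2\pi i}\oint_{|w|=1}V_0^n\frac{dw}w=b_n,\qquad\frac1{2\pi i}\oint_{|w|=1}V_0^n\,dh_j=-2n\delta_{nj}+b_{nj},$$
with real numbers satisfying $|b_n|\le C(2\eta)^n$ and $|b_{nj}|\le C(2\eta)^n2^j$.

Consider the system
$$2nc_n=b_n+\sum_{j\geq1}b_{nj}c_j$$
in the space of real sequences with norm $\sum2^j|c_j|$. For small $\eta$, a Neumann series gives a solution of norm $O(\eta)$. Put
$$W=w\exp\Big(\sum_jc_jh_j\Big).$$
Then $\oint V_0^n\,dW/W=0$ for all $n\geq1$. The map $W$ commutes with $*$ and is $O(\eta)$-close to the identity. So $V=V_0\circ W^{-1}$ is defined on the required annulus and has the required properties. ∎

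**The starting map.** On $\mathbb C^2$, put $I=\xi\eta$ and $\Omega=\frac i{2\pi}d\xi\wedge d\eta$. The involution $\iota(\xi,\eta)=(\bar\eta,\bar\xi)$ fixes the real plane, on which $I\ge0$. Let
$$F_0(\xi,\eta)=\big(e^{2\pi i(\omega_0+I)}\xi,\ e^{-2\pi i(\omega_0+I)}\eta\big).$$
Choose rationals $p_n/q_n\uparrow\omega_0$ with $q_n$ odd, and put $I_n=p_n/q_n-\omega_0<0$. Choose $\rho_n>0$ so small that the closed discs $|I-I_n|\le3\rho_n$ are disjoint and lie in $\operatorname{Re}I<0$. We modify both $F_0$ and the complex structure inside the *tubes* $|I-I_n|<3\rho_n$, within a fixed bidisc.

**Modification in one tube.** Drop the index from $p_n,q_n,\rho_n$. Use the coordinates $y=I-I_n$ and $\theta$, where $\xi=\sqrt I\,e^{2\pi i\theta}$. In these coordinates,
$$\Omega=dy\wedge d\theta,\qquad F_0=(\theta+p/q+y,\,y),\qquad\iota=(\bar\theta+\tfrac12,\,\bar y).$$
Take $V$ from Lemma 5, with $R$ so large that $\tilde V(\theta)=V(e^{2\pi iq\theta})$ is defined well beyond the part of the tube in the bidisc. For small $\varepsilon>0$, put
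$$\mathcal H=y^2/2+\varepsilon\tilde V(\theta).$$
Since $q$ is odd, $\mathcal H\circ\iota=\overline{\mathcal H}$. Let $G$ be the time-one map of $\mathcal H$, followed by translation of $\theta$ by $p/q$.

By the vanishing of all moments of $V$, the function $Y\big(\sqrt{1-2\varepsilon\tilde V/Y^2}-1\big)$ has zero mean in $\theta$ for $\rho/4<|Y|<4\rho$. Let $s(\theta,Y)$ be its primitive with zero mean. The relations
$$y=Y+\partial_\theta s,\qquad\Theta=\theta+\partial_Ys$$
define a holomorphic symplectic map $\Psi(\theta,y)=(\Theta,Y)$ for $\rho/2<|y|<3\rho$.

This map is $O(\varepsilon)$-close to the identity. It commutes with $\iota$ and with translation by $1/q$, and it satisfies $\mathcal H=Y^2/2$. Hence $\Psi\circ G=F_0\circ\Psi$.

Put $\tilde\Psi=\mathrm{id}+\chi(|y|)(\Psi-\mathrm{id})$, where $\chi$ is a smooth real cutoff equal to $1$ for $|y|\le1.5\rho$ and to $0$ for $|y|\ge2\rho$. Define a new complex structure, two-form and map as follows.

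- On $|y|<1.2\rho$, take the standard structure, $\Omega$ and $G$.
- On $|y|>\rho$, take the pull-backs by $\tilde\Psi$ of the standard structure, $\Omega$ and $F_0$.

The two definitions agree on the overlap and are compatible with $\iota$. They equal the original data for $|y|>2.5\rho$, and they tend to the original data in $C^\infty$ as $\varepsilon\to0$.

**All tubes together.** Choose $\varepsilon=\varepsilon_n>0$ so that the modification in the $n$-th tube has $C^n$-norm at most $2^{-n}$ in the coordinates $(\xi,\eta)$. Performing all the modifications gives a smooth almost complex structure $\mathbf J$, a smooth form $\Omega'$ and a smooth map $F$ near $0$.

Off the set $I=0$, the following statements hold by construction:

- the Nijenhuis tensor of $\mathbf J$ vanishes;
- $\Omega'$ is closed and of type $(2,0)$;
- $F$ is $\mathbf J$-holomorphic and preserves $\Omega'$;
- $\iota$ is antiholomorphic, commutes with $F$, and pulls $\Omega'$ back to its conjugate.

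By continuity they hold everywhere near $0$. By the Newlander–Nirenberg theorem, there are $\mathbf J$-holomorphic coordinates at $0$. We can choose them so that $\iota$ is complex conjugation.

The real plane thus acquires a new analytic structure, compatible with its smooth structure, in which $F$ and $\Omega'$ are real-analytic. In an analytic Darboux chart, $F$ is a germ of type (E). The real plane meets no tube, so $F=F_0$ and $\Omega'=\Omega$ there as smooth objects. Hence the normal form of $F$ is $\omega_0+I$.

**There is no analytic conjugacy.** Suppose that there were one. The rotation number of a real point is $\omega_0+I$, and it is invariant under conjugacy. So $I$ would be analytic on the real plane for the new structure. It would extend to a $\mathbf J$-holomorphic function $\mathcal I$ on a small bidisc.

Remove from that bidisc the set $I=0$ and the closed tubes $|I-I_n|\le2.5\rho_n$. For a suitable radius, what remains is connected, since it fibres in annuli over a connected planar domain. The complex structure is standard there, and $\mathcal I=I$ on the real plane. So $\mathcal I=I$ on this whole set.

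Take $n$ large. Analytic continuation into the $n$-th tube gives $\mathcal I-I_n=Y$ on $\rho<|y|<1.2\rho$, for $\theta$ near $\mathbb R$. It follows that
$$(\mathcal I-I_n)^2=y^2+2\varepsilon_n\tilde V(\theta)\quad\text{on }|y|<1.2\rho .$$
Fix a real $\theta$ with $\tilde V(\theta)\ne0$. The right side has two simple zeros in this disc, so it is not the square of a holomorphic function. This contradiction proves Theorem C. ∎
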